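\documentclass[12pt,twoside]{amsart}
\usepackage{times,amssymb,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\def \proof {\noindent {\bf Proof.}\ \ }
\def \qed {{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak} }

\begin{document}
\title{Divergence in the mean of interpolation on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on $\Sph^d,$ $d\ge 2,$ there is no choice of nodes for which Lagrange interpolation by spherical harmonics converges in $L^p$ for all continuous functions, however small $p>0$ is. In degree $L$ the norm of the interpolation operator from $C(\Sph^d)$ to $L^p(\Sph^d)$ is at least a power of $\log L.$ The same holds on every closed Riemannian manifold of dimension at least two, on balls and on simplices.
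\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be the surface measure on the unit sphere $\Sph^d\subset\R^{d+1}.$ For $0<p<\infty$ we write
\[
\|f\|_p^p=\int_{\Sph^d}|f|^p\,d\sigma,
\]
and we give the space $C(\Sph^d)$ of complex continuous functions the uniform norm. The spherical harmonics of degree at most $L$ span a space $\Pi_L$ of dimension $\pi_L\simeq L^d.$ An array is a sequence $\Z=\{\Z(L)\}_{L\ge 0}$ of finite subsets of $\Sph^d.$

\begin{definition}
The array $\Z$ is unisolvent if for every $L$ and every $f\in C(\Sph^d)$ there is exactly one $I_Lf\in\Pi_L$ that agrees with $f$ on $\Z(L).$ In this case $\#\Z(L)=\pi_L,$ and we put
\[
\|I_L\|_{C\to L^p}=\sup_{\|f\|_\infty\le 1}\|I_Lf\|_p .
\]
\end{definition}

Uniform convergence of $I_Lf$ for all continuous $f$ is impossible already when $d=1,$ by Faber's theorem. The classical remedy is convergence in the mean. Marcinkiewicz \cite{Mar36} showed that at the roots of unity $I_Lf\to f$ in $L^p$ for every continuous $f$ and every $p<\infty.$ Erd\H{o}s and Tur\'an \cite{ET37} proved $L^2$ convergence on an interval, at the zeros of orthogonal polynomials. Mean convergence also holds on the square, at the Padua points \cite{BDVX07}.

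Sloan \cite{Slo95} extended the theorem of Erd\H{o}s and Tur\'an to the sphere by giving up interpolation. His hyperinterpolation operator needs more than $\pi_L$ points when $d\ge2$ and $L\ge3,$ and in that range no interpolation operator has as small a norm from $C$ to $L^2,$ \cite{Slo97}. As far as we know, it has remained open whether $\|I_L\|_{C\to L^2}$ can stay bounded. A positive answer would follow from the existence of an array of the following kind with $p=2$ and $\#\Z(L)=\pi_L.$

\begin{definition}
The array $\Z$ is $L^p$-Marcinkiewicz-Zygmund ($L^p$-MZ) if there is $C>0$ such that, for all $L$ and all $P\in\Pi_L,$
\begin{equation}\label{MZ}
\frac{C^{-1}}{\pi_L}\sum_{z\in\Z(L)}|P(z)|^p\le\|P\|_p^p\le\frac{C}{\pi_L}\sum_{z\in\Z(L)}|P(z)|^p .
\end{equation}
\end{definition}

Marzo and Pridhnani \cite{MP14} gave a sufficient condition for (\ref{MZ}) in terms of the mesh norm. For every $\kappa>0$ there are $L^p$-MZ arrays with at most $(1+\kappa)\pi_L$ points for large $L,$ \cite{MOC10}. For $d\ge2$ and $p\ne2$ there are none with exactly $\pi_L$ points \cite{Mar07}, and the case $p=2$ is recorded as open in \cite{MP14}. Its Euclidean counterpart was settled recently: Ortega-Cerd\`a \cite{OC26} and Wan \cite{Wan26} proved that a ball has no Riesz basis of exponentials. Huang \cite{Hua26} deduced that weighted two-sided inequalities for polynomials on a ball require a positive proportion of extra points, and treated a spherical analogue.

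These results concern the two inequalities in (\ref{MZ}) together, and they do not decide the question of mean convergence. A bound for $\|I_L\|_{C\to L^2}$ amounts to the right hand inequality alone, with unknown weights in place of $1/\pi_L.$ It provides neither an upper frame bound nor separation of the points. For $p<2$ the information is weaker still.

\subsection{Main results}

Our first result is that mean convergence always fails. Here and below $d\ge2,$ and $\gamma$ is a positive number that depends only on $d.$

\begin{theorem}\label{thm_sphere}
For every $p>0$ there is $c=c(p,d)>0$ such that every unisolvent array in $\Sph^d$ satisfies
\[
\|I_L\|_{C\to L^p}\ge c\,(\log L)^{\gamma},\qquad L\ge2.
\]
Moreover, for every such array there is a residual set of functions $f\in C(\Sph^d)$ such that $\limsup_L\|I_Lf\|_p=\infty$ for all $p>0.$
\end{theorem}

The phenomenon is not special to the sphere, and it survives a small oversampling. Let $X$ and $V_L,$ $L\ge1,$ be one of the following.
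\begin{enumerate}
\item[(i)] $X$ is a closed Riemannian manifold of dimension $d,$ with its volume measure, and $V_L$ is spanned by the eigenfunctions of $-\Delta$ with eigenvalue at most $L^2.$
\item[(ii)] $X$ is a closed ball or simplex in $\R^d,$ with Lebesgue measure, and $V_L$ is the space of polynomials of total degree at most $L.$
\end{enumerate}
For $\kappa\ge0$ put
\[
M(\kappa,L)=\left(\log\Big(2+\frac{L}{1+\kappa L}\Big)\right)^{\gamma}.
\]

\begin{theorem}\label{thm_general}
Let $0<p,q<\infty.$ There is $c=c(X,p,q)>0$ with the following property. Let $Z\subset X$ have at most $(1+\kappa)\dim V_L$ points.
\begin{enumerate}
\item[(a)] If $T:C(X)\to L^p(X)$ is linear, $Tf$ depends only on $f|_Z,$ and $TP=P$ for all $P\in V_L,$ then $\|T\|\ge c\,M(\kappa,L).$
\item[(b)] If $w_z\ge0,$ $\sum_{z\in Z}w_z=1,$ and
\[
\|P\|_p\le K\Big(\sum_{z\in Z}w_z|P(z)|^q\Big)^{1/q}\quad\mbox{for all } P\in V_L,
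\]
then $K\ge c\,M(\kappa,L).$
\end{enumerate}
\end{theorem}

Thus a sequence of linear sampling operators that reproduce $V_L$ can converge in the mean for all continuous functions only if $\liminf\#Z(L)/\dim V_L>1.$ On the sphere no larger constant can replace $1$: least squares on the arrays of \cite{MOC10} converges in $L^2.$ Part (b) contains a quantitative negative answer to the question on $p=2$ in \cite{MP14}, with a proof that does not use \cite{OC26,Wan26}. The statement for the disc and the triangle should be compared with the positive result for the square.

Both theorems come from an estimate for prediction errors on a torus. Let $\T_R=(\R/2\pi R\mathbb{Z})^d,$ with normalized Haar measure $m$ and characters $e_\xi(x)=e^{i\xi\cdot x},$ $\xi\in\Gamma=R^{-1}\mathbb{Z}^d.$ We denote by $B(a,r)$ an open ball in $\R^d,$ by $B$ the unit ball and by $|B|$ its volume. A trigonometric polynomial will be called monic if for some $\theta\in\Sph^{d-1}$ it has the form
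\begin{equation}\label{monic}
g=1+\sum_{\xi\in\Gamma\cap B(-\theta,1)}a_\xi e_\xi .
\end{equation}

\begin{theorem}\label{thm_flat}
Let $0<\eta\le1/2$ and $R\ge1/\eta.$ If a probability measure $\mu$ on $\T_R$ is supported on at most $(1+\eta)|B|R^d$ points, then there is a monic $g$ with
\[
\|g\|_{L^2(\mu)}\le C_d\,\big(\log(1/\eta)\big)^{-\gamma}.
\]
\end{theorem}

Nothing is assumed about the position of the atoms or their masses. The statement is false for $d=1,$ as equally spaced points show.

We do not know the best value of $\gamma,$ and we prove no upper bound of logarithmic size. Our results also leave open convergence in measure, and the optimal growth of the norm of $I_L$ from $C$ to $C$ studied in \cite{WS01}.

\subsection{Outline of the paper}

Section 2 contains the proof of Theorem \ref{thm_flat}. As in the prediction theory of Szeg\H{o} and of Helson and Lowdenslager \cite{HL58}, we measure the distance from $1$ to the span of the characters in a convex set with the origin on its boundary. We let the set grow towards a ball, and we show that the geometric mean of this distance loses a fixed factor on each of about $\log\log(1/\eta)$ ranges of scales. Otherwise the residuals would give twice as many almost orthonormal vectors as a count of dimensions allows. Curvature enters through the fact that two translates of a sphere barely overlap, which is also the geometric input of \cite{OC26}. To remove the effect of the masses we combine a weak type $(1,1)$ estimate with positivity, an idea taken from De Philippis and Rindler \cite{DPR16}.

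In Section 3 we deduce Theorems \ref{thm_sphere} and \ref{thm_general}. We transplant the monic polynomials to small cubes in $X,$ and we obtain bounded data from an inequality of Grothendieck type.

The notation $A\lesssim B$ stands for $A\le CB,$ and $A\simeq B$ for $A\lesssim B\lesssim A.$ In Section 2 the implied constants depend only on $d.$ In Section 3 they may also depend on $X,$ $p$ and $q.$

\section{Prediction from a ball of frequencies}

In this section we work in $H=L^2(\mu),$ a space of dimension at most $(1+\eta)|B|R^d$ on which multiplication by $e_\xi$ is unitary. For $K\subset\R^d$ let $V(K)\subset H$ be the span of the $e_\xi$ with $\xi\in\Gamma\cap K.$ For $\theta\in\Sph^{d-1}$ and $\eps\ge0$ put
\[
\psi_{\theta,\eps}(\xi)=\xi\cdot\theta+\eps|\xi|+\tfrac12|\xi|^2,\qquad
K(\theta,\eps)=\{\xi\in\R^d:\psi_{\theta,\eps}(\xi)<0\}.
\]
Then $K(\theta,0)=B(-\theta,1),$ and
\begin{equation}\label{nest}
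\psi_{\theta',\eps'}(\xi)\le\psi_{\theta,\eps}(\xi)-\big(\eps-\eps'-|\theta-\theta'|\big)|\xi| .
\end{equation}
In particular $K(\theta,\eps)\subset K(\theta',\eps')$ when $|\theta-\theta'|\le\eps-\eps'.$

Let $\rho(\theta,\eps)\le1$ be the distance in $H$ from $1$ to $V(K(\theta,\eps)).$ If $\rho(\theta,0)=0$ for some $\theta$ there is nothing to prove, so we assume from now on that $\rho(\theta,0)>0$ for all $\theta.$ This implies that
\begin{equation}\label{indep}
\dim V(B(a,r))=\#\big(\Gamma\cap B(a,r)\big),\qquad a\in\R^d,\quad r<1.
\end{equation}
Indeed, take a nontrivial linear relation among these characters. It has at least two terms. Let $\xi_0$ be a frequency in it at maximal distance from $a,$ and let $\theta$ be the direction of $\xi_0-a.$ All the other frequencies lie in $\xi_0+B(-\theta,1),$ so $\rho(\theta,0)=0.$

With $d\theta$ the normalized measure on $\Sph^{d-1},$ define
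\[
\Phi(\eps)=\int_{\Sph^{d-1}}\log\rho(\theta,\eps)^2\,d\theta .
\]
This is a nondecreasing function of $\eps,$ and $\Phi\le0.$ Let $A=10d+7.$

\begin{proposition}\label{step}
There are $\eps_0,\delta_0\in(0,1/2),$ depending only on $d,$ such that
\[
\Phi(\eps^A)\le\Phi(\eps)-\delta_0\qquad\mbox{whenever } \eps\le\eps_0 \mbox{ and } \eta\le\eps^A .
\]
\end{proposition}

We first show that the proposition gives the theorem.
\vskip 0.2cm

\proof [Theorem \ref{thm_flat}]
If $\eta>\eps_0$ take $g=1.$ Otherwise let $J$ be the largest integer with $\eps_0^{A^J}\ge\eta.$ Applying the proposition $J$ times we get $\Phi(0)\le-J\delta_0.$ Hence for some $\theta$
\[
\rho(\theta,0)\le e^{-J\delta_0/2}\lesssim\big(\log(1/\eta)\big)^{-\gamma},\qquad\gamma=\frac{\delta_0}{2\log A}.
\]
\qed

For the rest of the section $\eps$ is small in terms of $d,$ and
\[
h=\eps^{10d+6},\qquad\eps'=\eps^A=\eps h,\qquad 1/R\le\eta\le\eps'.
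\]
Put
\[
D(\theta)=\log\frac{\rho(\theta,\eps)^2}{\rho(\theta,\eps')^2}\ge0,\qquad
\delta=\int D\,d\theta=\Phi(\eps)-\Phi(\eps'),
\]
and let $D^*(\omega)$ be the mean of $D$ over the cap $|\theta-\omega|\le\eps/8.$

Let $u(\theta,\eps)$ be the component of $1$ orthogonal to $V(K(\theta,\eps)),$ divided by its norm $\rho(\theta,\eps).$ Suppose that $u,u'$ are two such unit vectors, coming from sets $K\subset K'$ with distances $\rho\ge\rho'.$ Then $\la u,u'\ra=\rho'/\rho,$ and so $\|u-u'\|^2\le\log(\rho^2/\rho'^2).$ We abbreviate $u_\omega=u(\omega,\eps/2).$ If $|\theta-\omega|\le\eps/8,$ then (\ref{nest}) gives $K(\theta,\eps)\subset K(\omega,\eps/2)\subset K(\theta,\eps'),$ and therefore
\begin{equation}\label{close}
\|u_\omega-u(\theta,\eps')\|^2\le D(\theta).
\end{equation}

The next lemma says that nearby modulations of $u_\omega$ are almost orthonormal when $D^*(\omega)$ is small. We write $\|\cdot\|_{S^1}$ and $\|\cdot\|_{S^2}$ for the trace norm and the Hilbert-Schmidt norm.

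\begin{lemma}\label{gram}
Let $\omega\in\Sph^{d-1},$ and let $Y\subset\Gamma$ be contained in a cube of side $\eps^3.$ The Gram matrix $G$ of the vectors $e_\xi u_\omega,$ $\xi\in Y,$ satisfies
\[
\|G-\mathrm{Id}\|_{S^1}\lesssim\big(D^*(\omega)^{1/4}+\eps\big)\,\#Y .
\]
\end{lemma}

Its proof is postponed to the end of the section.
\vskip 0.2cm

\proof [Proposition \ref{step}]
We may assume that $\delta\le1.$ Put $\alpha=\delta^{1/4}+\eps.$ It is enough to show that $\alpha\gtrsim1.$

\smallskip
\noindent{\it Step 1. Many unit vectors in a small subspace.}
For $a\in[0,\eps^2]^d$ let
\[
Y_a=\big\{\xi\in\Gamma:\big||\xi-a|-1\big|<h\big\},\qquad
W_a=H\ominus V\big(B(a,1-h-4\eps')\big).
\]
Put $n=2dh|B|R^d.$ We count lattice points, with error $O(R^{d-1})=O(\eps n),$ and use (\ref{indep}) and the bound for $\dim H.$ This gives
\begin{equation}\label{count}
\#Y_a=(1+O(\eps))\,n,\qquad\dim W_a\le(1+O(\eps))\,\frac n2 .
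\end{equation}
For $\xi\in Y_a$ let $\theta=\theta_{\xi,a}$ be the direction of $\xi-a,$ and put $z_{\xi,a}=e_\xi\,u(\theta,\eps').$ If $\zeta\in B(a,1-h-4\eps'),$ then $|\zeta-\xi+\theta|<1-4\eps'$ and $|\zeta-\xi|<2,$ so
\[
\psi_{\theta,\eps'}(\zeta-\xi)=\tfrac12\big(|\zeta-\xi+\theta|^2-1\big)+\eps'|\zeta-\xi|<0 .
\]
Hence $z_{\xi,a}$ is a unit vector in $W_a.$

\smallskip
\noindent{\it Step 2. Approximations that do not depend on $a.$}
Partition $\R^d$ by a grid of cubes of side $\eps^3.$ Let $\mathcal B$ be the family of those cubes that meet the shell $\big||\xi|-1\big|\le2\sqrt d\,\eps^2.$ They cover every $Y_a.$ There are $\simeq\eps^{2-3d}$ of them, and each contains $\simeq\eps^{3d}R^d$ points of $\Gamma.$ Let $\omega_b$ be the direction of the centre of $b\in\mathcal B,$ and put $x_\xi=e_\xi u_{\omega_b}$ for $\xi\in b\cap\Gamma.$ If also $\xi\in Y_a,$ then $|\theta_{\xi,a}-\omega_b|\lesssim\eps^2,$ and (\ref{close}) gives
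\begin{equation}\label{xz}
\|x_\xi-z_{\xi,a}\|^2\le D(\theta_{\xi,a}).
\end{equation}

Let $X_b:\ell^2(b\cap\Gamma)\to H$ send the standard basis to the vectors $x_\xi.$ Take its polar decomposition $X_b=U_b|X_b|,$ and let $y_\xi$ be the images of the standard basis under $U_b.$ Since $U_b$ is a contraction,
\begin{equation}\label{bessel}
\|y_\xi\|\le1,\qquad\sum_{\zeta\in b\cap\Gamma}|\la v,y_\zeta\ra|^2\le\|v\|^2\quad(v\in H).
\end{equation}
As $(s-1)^2\le|s^2-1|$ for $s\ge0,$ Lemma \ref{gram} gives
\[
\sum_{\xi\in b\cap\Gamma}\|x_\xi-y_\xi\|^2\le\big\||X_b|-\mathrm{Id}\big\|_{S^2}^2
\le\|X_b^*X_b-\mathrm{Id}\|_{S^1}\lesssim\big(D^*(\omega_b)^{1/4}+\eps\big)\eps^{3d}R^d .
\]
A given direction is within $\eps/8$ of $\omega_b$ for $O(\eps^{d-1}\#\mathcal B)$ cubes $b.$ So the average of $D^*(\omega_b)$ over $\mathcal B$ is $O(\delta).$ Summing over all the cubes, by H\"older's inequality,
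\begin{equation}\label{xy}
\sum_{\xi}\|x_\xi-y_\xi\|^2\lesssim\alpha\,\eps^2R^d .
\end{equation}

\smallskip
\noindent{\it Step 3. A random centre.}
Let $a$ be uniformly distributed in $[0,\eps^2]^d.$ In the sum below we substitute $v=\xi-a.$ Each $v$ comes from $O(\eps^{2d}R^d)$ points $\xi,$ so
\[
\E\sum_{\xi\in Y_a}D(\theta_{\xi,a})\lesssim R^d\int_{||v|-1|<h}D(v/|v|)\,dv\lesssim\delta n .
\]
A given $\xi$ belongs to $Y_a$ with probability $O(h\eps^{-2}).$ Together with (\ref{xz}) and (\ref{xy}) this yields
\begin{equation}\label{E1}
\E\sum_{\xi\in Y_a}\|y_\xi-z_{\xi,a}\|^2\lesssim\alpha n .
\end{equation}
Let $Y_a'$ consist of the points of $Y_a$ at distance at least $\eps^4$ from the boundary of their cube. The cubes of $\mathcal B$ contain $O(\eps^3R^d)$ points of $\Gamma$ that violate this condition, so
\begin{equation}\label{E2}
\E\,\#(Y_a\setminus Y_a')\lesssim\eps n .
\end{equation}

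Now let $|\xi-\zeta|\ge\eps^4.$ If both points are in $Y_a,$ then $\big||\xi-a|^2-|\zeta-a|^2\big|\le4h.$ This confines $a$ to a slab of width at most $4h\eps^{-4}.$ Since $d\ge2,$ a sphere of radius between $1/2$ and $2$ meets a slab of width $w$ in a set of surface measure $O(\sqrt w).$ We apply this to the spheres centred at $\xi,$ and find that $\xi,\zeta\in Y_a$ has probability
\[
\lesssim\eps^{-2d}\,h\,(h\eps^{-4})^{1/2}=h\,\eps^{3d+1}.
\]
By (\ref{bessel}), the sum of $|\la y_\xi,y_\zeta\ra|^2$ over all pairs is $\lesssim R^d\,\#\mathcal B\lesssim\eps^{-3d}R^d.$ Let $\Sigma_a$ be the sum of these numbers over the pairs $\xi,\zeta\in Y_a'$ that lie in different cubes. We conclude that
\begin{equation}\label{E3}
\E\,\Sigma_a\lesssim\eps n .
\end{equation}

\smallskip
\noindent{\it Step 4. Conclusion.}
Fix $a$ for which the three random variables in (\ref{E1}), (\ref{E2}) and (\ref{E3}) are all $O(\alpha n).$ Let $P$ be the orthogonal projection onto $W_a,$ and let $S=\sum_{\xi\in Y_a'}\la\cdot,y_\xi\ra y_\xi.$ By Step 1 we have $\|Py_\xi\|^2\ge1-2\|y_\xi-z_{\xi,a}\|.$ The Cauchy-Schwarz inequality then gives
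\[
\operatorname{tr}(PS)=\sum_{\xi\in Y_a'}\|Py_\xi\|^2\ge\big(1-O(\sqrt\alpha)\big)\,n .
\]
On the other hand, using (\ref{bessel}) for the pairs in the same cube,
\[
\|S\|_{S^2}^2=\sum_{\xi,\zeta\in Y_a'}|\la y_\xi,y_\zeta\ra|^2\le\#Y_a'+\Sigma_a\le(1+O(\alpha))\,n .
\]
Since $\operatorname{tr}(PS)\le(\dim W_a)^{1/2}\|S\|_{S^2},$ it follows from (\ref{count}) that
\[
1-O(\sqrt\alpha)\le\frac{1+O(\alpha)}{\sqrt2}.
\]
Therefore $\alpha\gtrsim1.$
\qed

\proof [Lemma \ref{gram}]
Consider the probability measure $\nu=|u_\omega|^2\mu.$ We will show that, after smoothing, it is close to $m.$ For $|\theta-\omega|\le\eps/8$ put $\nu_\theta=u_\omega\,\overline{u(\theta,\eps')}\,\mu.$ By (\ref{close}) the total variation of $\nu-\nu_\theta$ is at most $D(\theta)^{1/2}.$ We claim that, for $t\in\Gamma,$
\begin{equation}\label{gap}
\int e_{-t}\,d\nu_\theta=0\qquad\mbox{if } 0<|t|\le\eps^2 \mbox{ and } t\cdot\theta\ge\eps^2|t| .
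\end{equation}
Indeed, for such $t$ we have $\psi_{\theta,\eps'}(-t)\le(\eps'-\eps^2/2)|t|<0.$ If $\xi\in K(\omega,\eps/2)\cup\{0\},$ then $\psi_{\theta,\eps'}(\xi)\le-\eps|\xi|/4$ by (\ref{nest}), and so
\[
\psi_{\theta,\eps'}(\xi-t)\le\psi_{\theta,\eps'}(\xi)+|\xi||t|+\psi_{\theta,\eps'}(-t)<0 .
\]
Thus $e_{-t}u_\omega\in V(K(\theta,\eps')),$ which is orthogonal to $u(\theta,\eps').$ This proves (\ref{gap}).

Next we choose $\theta_1,\dots,\theta_d$ in the cap $|\theta-\omega|\le\eps/8$ such that
\begin{equation}\label{basis}
D(\theta_j)\lesssim D^*(\omega),\qquad\max_j|t\cdot\theta_j|\gtrsim\eps|t|\quad(t\in\R^d).
\end{equation}
The second property holds for the $d$ vectors $\omega$ and $\omega\cos(\eps/16)+v_i\sin(\eps/16),$ where $v_1,\dots,v_{d-1}$ is an orthonormal basis of $\omega^\perp.$ It persists if each of them is moved by at most $c\eps,$ with $c=c(d)$ small. In each of these $d$ smaller caps we take a point where $D$ does not exceed its mean on that cap.

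Fix a partition of unity $\{\chi_j^\pm\}_{1\le j\le d}$ on $\R^d\setminus\{0\},$ smooth and homogeneous of degree zero, with $\chi_j^\pm(s)$ supported where $\pm s_j\ge\frac12\max_i|s_i|.$ Let $T_j^\pm$ be the Fourier multiplier on $\T_R$ with symbol $\chi_j^\pm(t\cdot\theta_1,\dots,t\cdot\theta_d)$ for $t\ne0,$ and $0$ for $t=0.$ For trigonometric polynomials $f$ we have
\begin{equation}\label{weak}
m\{|T_j^\pm f|>\lambda\}\lesssim\lambda^{-1}\|f\|_{L^1(m)},\qquad\lambda>0,
\end{equation}
with a constant that depends only on $d.$ In fact, a smooth homogeneous multiplier of degree zero is of weak type $(1,1)$ on $\R^d,$ \cite[Chapters II and III]{Ste70}, and its weak type norm is unchanged by an invertible linear substitution. The estimate passes to $\T_R$ by the usual transference: for $f$ of mean zero, apply it to $f(x)\phi(x/r),$ with $\phi$ as below, and let $r\to\infty.$

Fix a Schwartz function $\phi\ge0$ on $\R^d$ with integral $1$ and Fourier transform supported in $B.$ Put $\phi_\eps(y)=\eps^{2d}\phi(\eps^2y).$ Let $w$ and $w_j$ be the densities of $\phi_\eps*\nu$ and $\phi_\eps*\nu_{\theta_j}$ with respect to $m.$ They are trigonometric polynomials, and
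\[
w\ge0,\qquad\int w\,dm=1,\qquad\|w-w_j\|_{L^1(m)}\lesssim D^*(\omega)^{1/2}.
\]
By (\ref{basis}), the symbol of $T_j^\pm$ is supported where $\pm t\cdot\theta_j\ge\eps^2|t|.$ So (\ref{gap}) gives $T_j^+w_j=0$ and $T_j^-\overline{w_j}=0,$ whence
\[
w-1=\sum_{j=1}^d\Big(T_j^+(w-w_j)+T_j^-(w-\overline{w_j})\Big).
\]
Now we use (\ref{weak}) and the positivity of $w.$ For every $\lambda>0,$
\[
\|w-1\|_{L^1(m)}=2\int(1-w)_+\,dm\le2\lambda+2\,m\{|w-1|>\lambda\}\lesssim\lambda+\lambda^{-1}D^*(\omega)^{1/2}.
\]
Hence $\|w-1\|_{L^1(m)}\lesssim D^*(\omega)^{1/4}.$

Finally, fix $\xi_0\in Y$ and consider the column vector $v(x)=(e_{\xi-\xi_0}(x))_{\xi\in Y}.$ The rank one matrix $N(x)=v(x)v(x)^*$ satisfies $G=\int N\,d\nu$ and $\mathrm{Id}=\int N\,dm,$ and also
\[
\|N(x)\|_{S^1}=\#Y,\qquad\|N(x+y)-N(x)\|_{S^1}\lesssim\eps^3|y|\,\#Y .
\]
Comparing both $G$ and $\mathrm{Id}$ with $\int Nw\,dm,$ we obtain
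\[
\|G-\mathrm{Id}\|_{S^1}\lesssim\Big(\eps^3\int|y|\,\phi_\eps(y)\,dy+\|w-1\|_{L^1(m)}\Big)\#Y
\lesssim\big(\eps+D^*(\omega)^{1/4}\big)\#Y .
\]
\qed

\section{Divergence of the interpolation operators}

In this section we prove Theorems \ref{thm_sphere} and \ref{thm_general}. By H\"older's inequality we may assume that $0<p\le2.$ What we extract from Theorem \ref{thm_flat} is the following vector-valued statement.

\begin{proposition}\label{core}
Let $Z\subset X$ have at most $(1+\kappa)\dim V_L$ points. There are finitely many $P_i\in V_L$ such that
\[
\sum_i|P_i(z)|^2\le1\quad(z\in Z),\qquad\Big\|\Big(\sum_i|P_i|^2\Big)^{1/2}\Big\|_p\gtrsim M(\kappa,L).
\]
\end{proposition}

To pass to a single function we use a form of Grothendieck's inequality, which for $p<1$ goes back to Maurey \cite{Mau74}; see also \cite{Pis12}. For completeness we include the classical proof by truncation.

\begin{lemma}\label{groth}
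Let $Z$ be a finite set and let $T:\ell^\infty(Z)\to L^p(X)$ be linear. For every finite family $f_i\in\ell^\infty(Z),$
\[
\Big\|\Big(\sum_i|Tf_i|^2\Big)^{1/2}\Big\|_p\le C_p\|T\|\max_{z\in Z}\Big(\sum_i|f_i(z)|^2\Big)^{1/2}.
\]
\end{lemma}

\proof
Let $\Theta$ be the best constant that can replace $C_p\|T\|.$ It is finite because $Z$ is finite. Suppose that $\sum_i|f_i|^2\le1$ on $Z.$ Let $G_i$ be independent standard complex Gaussian variables, $a_p=\E|G_i|^p,$ and $\Xi=\sum_iG_if_i.$ For $r>0$ write $\Xi=\Xi'+\Xi'',$ where $\Xi'=\Xi\,1_{\{|\Xi|\le r\}}.$ Then $\E|\Xi''(z)|^2\le b_r^2$ for all $z,$ with $b_r$ depending only on $r$ and $b_r\to0$ as $r\to\infty.$

Expand the random variables $\Xi''(z),$ $z\in Z,$ in an orthonormal basis of their span. The coefficients are functions $h_k\in\ell^\infty(Z)$ with $\sum_k|h_k|^2\le b_r^2$ and $\E|T\Xi''|^2=\sum_k|Th_k|^2.$ Since $p\le2,$ it follows that $\E\|T\Xi''\|_p^p\le\Theta^pb_r^p.$ Therefore
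\[
a_p\Big\|\Big(\sum_i|Tf_i|^2\Big)^{1/2}\Big\|_p^p=\E\|T\Xi\|_p^p\le2r^p\|T\|^p+2\Theta^pb_r^p .
\]
Take the supremum over all families, and choose $r$ with $2b_r^p\le a_p/2.$
\qed

The main theorems follow quickly from these two statements.
\vskip 0.2cm

\proof [Theorem \ref{thm_general}]
Let $P_i$ be as in Proposition \ref{core}. In (a), every function on $Z$ extends to a continuous function on $X$ with the same uniform norm. So $T$ induces an operator on $\ell^\infty(Z)$ of norm $\|T\|$ that maps $P_i|_Z$ to $P_i,$ and Lemma \ref{groth} gives the result. In (b) we may increase $q$ and assume that $q\ge p.$ We apply the hypothesis to $P=\sum_iG_iP_i$ and take expectations:
\[
a_p\Big\|\Big(\sum_i|P_i|^2\Big)^{1/2}\Big\|_p^p\le K^p\Big(\sum_zw_z\,\E|P(z)|^q\Big)^{p/q}\le K^pa_q^{p/q}.
\]
\qed

\proof [Theorem \ref{thm_sphere}]
On $\Sph^d$ we have $\Pi_L=V_{L'}$ with $L'=\sqrt{L(L+d-1)},$ so the estimate is Theorem \ref{thm_general}(a) with $\kappa=0.$ The Banach-Steinhaus theorem holds for operators from a Banach space into $L^p$ for every $p>0.$ It shows that the functions with $\sup_L\|I_Lf\|_p<\infty$ form a set of the first category. Take the union of these sets over $p=1/k,$ $k\ge1.$
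\qed

It remains to prove Proposition \ref{core}. The first step makes Theorem \ref{thm_flat} independent of the masses.

\begin{lemma}\label{family}
Let $\eta$ and $R$ be as in Theorem \ref{thm_flat}, and let $Z\subset\T_R$ have at most $(1+\eta)|B|R^d$ points. There are $O(R^d)$ exponential sums $f_i$ on $\R^d$ with the following properties.
\begin{enumerate}
\item Each $f_i$ has $O(R^d)$ terms, with frequencies in $\overline B$ and coefficients $O(R^{d/p}).$
\item The function $F=(\sum_i|f_i|^2)^{1/2}$ is $2\pi R\mathbb{Z}^d$-periodic, and $\int F^p\,dm=1.$
\item $F\lesssim(\log(1/\eta))^{-\gamma}$ on $Z.$
\end{enumerate}
If $\#Z<\#(\Gamma\cap B),$ we can take a single $f_i$ and have $F=0$ on $Z.$
\end{lemma}

\proof
Suppose that $Z\ne\emptyset,$ and let $\tau$ be the bound in Theorem \ref{thm_flat}. Let $\mathcal C\subset\R^Z$ be the convex hull of the vectors $(|g(z)|^2)_{z\in Z},$ with $g$ monic. Then $\mathcal C$ meets the open convex set $\{v:\max_zv_z<2\tau^2\}.$ Otherwise a separating functional, once normalized, would be a probability measure $\mu$ on $Z$ with $\int|g|^2d\mu\ge2\tau^2$ for all monic $g,$ against Theorem \ref{thm_flat}. By Carath\'eodory's theorem there are at most $\#Z+1$ monic polynomials $g_i,$ with directions $\theta_i,$ and numbers $\lambda_i>0$ with sum $1,$ such that
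\[
\sum_i\lambda_i|g_i(z)|^2<2\tau^2,\qquad z\in Z.
\]

Every monic $g$ satisfies $\int\log|g|\,dm\ge0.$ Indeed, the frequencies in the sum in (\ref{monic}) have $\xi\cdot\theta<0.$ So $s\mapsto g(x+s\theta)$ is bounded and analytic in the lower half-plane, and it tends to $1$ as $s\to-i\infty,$ uniformly in $x.$ The logarithm of its modulus is at most the Poisson integral of the boundary values. Integrating in $x$ and letting $s\to-i\infty$ gives the claim. By Jensen's inequality,
\[
\Lambda^p:=\int\Big(\sum_i\lambda_i|g_i|^2\Big)^{p/2}dm\ge\exp\Big(p\sum_i\lambda_i\int\log|g_i|\,dm\Big)\ge1 .
\]
Put $f_i(x)=\Lambda^{-1}\lambda_i^{1/2}e^{i\theta_i\cdot x}g_i(x).$ Properties (2) and (3) hold, and the frequencies are in $\overline B.$ By Bernstein's inequality $|f_i|\ge\frac12\|f_i\|_\infty$ on some ball of radius $1/2.$ Hence $\|f_i\|_\infty\lesssim R^{d/p},$ and this bounds the coefficients.

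If $\#Z<\#(\Gamma\cap B),$ some nonzero trigonometric polynomial with spectrum in $B$ vanishes on $Z.$ We normalize it in $L^p(m),$ and bound its coefficients in the same way.
\qed

Let now $X$ be a closed manifold and let $L$ be large. We cut $X$ into almost Euclidean cubes of side $s=L^{-3/4}.$ Fix a smooth triangulation with each simplex inside a chart. Divide each simplex by the coordinate grid of step $L^{-1/2},$ and discard the cells that meet its boundary. In each remaining cell change coordinates linearly, so that the metric is Euclidean at the centre. In the new coordinates $u$ we have, on the cell,
\[
\Delta=\sum_{j,k}g^{jk}\partial_j\partial_k+\sum_jb^j\partial_j,\qquad g^{jk}=\delta^{jk}+O(L^{-1/2}),
\]
and the derivatives of each order of $g^{jk}$ and $b^j$ are uniformly bounded. Divide the cell by a grid of step $s$ in these coordinates, and keep the open cubes contained in it. We obtain a family $\mathcal Q$ of disjoint cubes with
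\begin{equation}\label{cubes}
\#\mathcal Q=\big(1+O(L^{-1/4})\big)\vol(X)\,s^{-d}.
\end{equation}

Put $\beta=L^{-1/16}.$ For $Q\in\mathcal Q$ let $Q'$ be the concentric cube of side $(1-\beta)s.$ Choose $\chi_Q\in C_c^\infty(Q)$ with $0\le\chi_Q\le1,$ $\chi_Q=1$ on $Q',$ and derivatives of order $l$ bounded by $C_l(\beta s)^{-l}.$ Let $S_L$ be the orthogonal projection onto $V_L.$ We will use the following form of Weyl's law, \cite{Hor68}:
\begin{equation}\label{weyl}
\dim V_L=\big(1+O(L^{-1})\big)(2\pi)^{-d}|B|\vol(X)L^d .
\end{equation}

\begin{lemma}\label{quasi}
Let $Q\in\mathcal Q,$ $|\zeta|\le(1-\beta)L,$ and $\Psi(u)=\chi_Q(u)e^{i\zeta\cdot u}.$ For every $k$ we have $\|\Psi-S_L\Psi\|_\infty\le C_kL^{-k}.$
\end{lemma}

\proof
For $a\in C_c^\infty(Q)$ we have $(-\Delta-|\zeta|^2)(ae^{i\zeta\cdot u})=(\mathcal Da)e^{i\zeta\cdot u},$ where
\[
\mathcal Da=\sum_{j,k}(g^{jk}-\delta^{jk})\zeta_j\zeta_k\,a-2i\sum_{j,k}g^{jk}\zeta_j\partial_ka-i\sum_jb^j\zeta_j\,a-\Delta a .
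\]
Note that $\beta s=L^{-13/16}.$ If the derivatives of $a$ of each order $l\ge0$ are $O(N(\beta s)^{-l}),$ then those of $\mathcal Da$ are $O(NL^{2-3/16}(\beta s)^{-l}).$ So $\|\mathcal D^r\chi_Q\|_\infty\le C_rL^{(2-3/16)r}$ for every $r.$

Let $\varphi_j$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_j^2.$ If $\lambda_j>L,$ then $\lambda_j^2-|\zeta|^2\ge\beta\lambda_j^2.$ Since $\Delta$ is self-adjoint,
\[
|\la\Psi,\varphi_j\ra|\le C_r\Big(\frac{L^{2-3/16}}{\beta\lambda_j^2}\Big)^r=C_rL^{-r/8}\Big(\frac L{\lambda_j}\Big)^{2r}.
\]
By the Sobolev embedding $\|\varphi_j\|_\infty\lesssim\lambda_j^{d}.$ Now sum over $\lambda_j>L,$ using (\ref{weyl}), with $r$ large.
\qed

\proof [Proposition \ref{core}]
We may assume that $\kappa+1/L$ is smaller than a constant depending on $X$ and $p,$ since otherwise $P_1=1$ will do.

We begin with the case of a closed manifold. Put $R=(1-\beta)^2Ls/2\pi\simeq L^{1/4}.$ For each $Q\in\mathcal Q,$ the map $u\mapsto(1-\beta)Lu$ sends $Q'$ onto a fundamental domain of $\T_R.$ It sends $Z\cap Q$ to a set $Z_Q\subset\T_R.$ By (\ref{cubes}) and (\ref{weyl}),
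\begin{equation}\label{mean}
\frac1{\#\mathcal Q}\sum_{Q\in\mathcal Q}\#Z_Q\le\big(1+O(\kappa+\beta)\big)|B|R^d .
\end{equation}
Whenever Lemma \ref{family} applies to $Z_Q,$ we denote its functions by $f_{Q,i}$ and $F_Q,$ and we put
\[
\Psi_{Q,i}(u)=\chi_Q(u)\,f_{Q,i}\big((1-\beta)Lu\big),\qquad P_{Q,i}=S_L\Psi_{Q,i}\in V_L .
\]
The number of these functions, the number of their terms and the size of their coefficients are all bounded by a fixed power of $L.$ So Lemma \ref{quasi} gives, for every $k,$
\begin{equation}\label{error}
\sum_{Q,i}\|\Psi_{Q,i}-P_{Q,i}\|_\infty\le C_kL^{-k}.
\end{equation}
Moreover, $(\sum_i|\Psi_{Q,i}|^2)^{1/2}$ vanishes outside $Q.$ It is at most $F_Q((1-\beta)Lu)$ on $Q,$ with equality on $Q'.$ In particular the integral of its $p$-th power is $\gtrsim s^d.$

Suppose first that $\#Z_Q<\#(\Gamma\cap B)$ for some $Q.$ The last part of Lemma \ref{family} gives a single function $\Psi_{Q,1}$ that vanishes on $Z$ and has $\|\Psi_{Q,1}\|_p\gtrsim s^{d/p}.$ By (\ref{error}) with $k$ large, a multiple of $P_{Q,1}$ is bounded by $1$ on $Z$ and has $L^p$ norm at least $L.$ This is more than we need.

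Otherwise $\#Z_Q\ge(1-O(1/R))|B|R^d$ for every $Q.$ We apply Markov's inequality to the excess of $\#Z_Q$ over this lower bound. By (\ref{mean}), at least half of the cubes satisfy
\[
\#Z_Q\le(1+\eta)|B|R^d,\qquad\eta=C(\kappa+\beta),
\]
for a suitable constant $C\ge1.$ Here $1/R\le\eta\le1/2,$ and $(\log(1/\eta))^\gamma\gtrsim M(\kappa,L).$ We use Lemma \ref{family} on these cubes. They are disjoint, so
\[
\max_{z\in Z}\Big(\sum_{Q,i}|\Psi_{Q,i}(z)|^2\Big)^{1/2}\lesssim\frac1{M(\kappa,L)},\qquad
\int_X\Big(\sum_{Q,i}|\Psi_{Q,i}|^2\Big)^{p/2}\gtrsim s^d\,\#\mathcal Q\gtrsim1 .
\]
By (\ref{error}) the same two estimates hold for the $P_{Q,i}.$ Multiplying them by a common factor finishes the proof in this case.

Finally, let $X$ be a ball or a simplex, which after an affine change of variables we take to be the standard one. The map $x\mapsto(x_1,\dots,x_d)$ identifies the closure of the hemisphere $U=\{x\in\Sph^d:x_{d+1}>0\}$ with the ball. It identifies $V_L$ with the functions in $\Pi_L$ that are even in $x_{d+1}.$ Likewise, $x\mapsto(x_1^2,\dots,x_d^2)$ identifies the closure of the positive orthant $U\subset\Sph^d$ with the simplex, and $V_L$ with the functions in $\Pi_{2L}$ that are even in every variable. Let $\mathcal G$ be the corresponding group of sign changes. Let $L'^2$ be the largest eigenvalue in $\Pi_L$ or in $\Pi_{2L},$ respectively. In both cases
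\[
\dim V_L=\binom{L+d}{d}=\big(1+O(L^{-1})\big)(2\pi)^{-d}|B|\,\sigma(U)\,L'^d .
\]

We repeat the argument on $\Sph^d$ with $L'$ in place of $L,$ using only the cubes in $U$ at distance at least $L^{-1/2}$ from $\partial U.$ Then (\ref{mean}) still holds. We replace each $\Psi_{Q,i}$ by the sum of its images under $\mathcal G.$ This does not change it on $\overline U,$ and it makes $P_{Q,i}$ invariant, because $\mathcal G$ commutes with the spectral projection.

It only remains to change the measure. Lebesgue measure on $X$ corresponds to a constant multiple of $x_{d+1}\,d\sigma$ or of $x_1\cdots x_{d+1}\,d\sigma.$ On all our cubes this density is at least a fixed negative power of $L,$ which suffices in the first alternative above. It is also $\gtrsim1$ on at least three quarters of the cubes, which suffices in the second.
\qed

\end{document}
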